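\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,times}
\usepackage[parfill]{parskip}
\usepackage[margin=2.54cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem \ref{Main}}
\newtheorem*{thmB}{Theorem \ref{Surf}}
\newenvironment{claimproof}{\par\noindent\underline{Proof:}\space}{\hspace{1mm}$\blacksquare$}
\newcommand{\ew}{\textnormal{ew}}

\title{Two Precolored Vertices at Any Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{center}\textbf{Abstract}\end{center}
We prove the following strengthening of Thomassen's 5-choosability theorem: If all but two vertices of a planar graph have lists of size at least five, then every proper precoloring of the remaining two vertices extends to a list-coloring of the whole graph. This settles Albertson's precoloring problem for two vertices. The conclusion was previously known for vertices which are cofacial, far apart, or not separated by a cycle of length at most four. It is false for three vertices. We deduce that the same result holds on a surface of Euler genus $g$ when the edge-width is $\Omega(\log g)$, and that, in the theorem of Dvo\v{r}\'ak, Lidick\'y, Mohar, and Postle on distant precolored vertices, each vertex can be replaced by an arbitrary pair of vertices.

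\section{Background and Motivation}

Graphs in this paper are finite and simple. A \emph{list-assignment} $L$ for a graph $G$ gives each vertex $x$ a finite set $L(x)$ of colors. An \emph{$L$-coloring} of $G$ is a proper coloring $\phi$ with $\phi(x)\in L(x)$ for every $x$, and an $L$-coloring of a set $X\subseteq V(G)$ is an $L$-coloring of $G[X]$. We call $G$ \emph{5-choosable} if it has an $L$-coloring whenever all lists have size at least five. Thomassen \cite{Th} obtained the 5-choosability of planar graphs from the following statement.

\begin{theorem}\label{Thom}
Let $G$ be a plane graph with outer cycle $C$ and let $xy\in E(C)$. Suppose that the vertices of $G\setminus C$ have lists of size at least five and the vertices of $C\setminus\{x,y\}$ have lists of size at least three. Then every $L$-coloring of $\{x,y\}$ extends to an $L$-coloring of $G$.
\end{theorem}

Postle and Thomas \cite{PT1} proved a companion result, conjectured by Hutchinson, in which the two special vertices need not be adjacent.

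\begin{theorem}\label{TwoTwo}
Let $G$ be a plane graph with outer cycle $C$ and let $x,y\in V(C)$. Suppose that the vertices of $G\setminus C$ have lists of size at least five, the vertices of $C\setminus\{x,y\}$ have lists of size at least three, and $x,y$ have lists of size at least two. Then $G$ is $L$-colorable.
\end{theorem}

Albertson \cite{Al} asked whether a planar graph with 5-lists can still be colored after a set of vertices has been precolored, provided that these vertices are pairwise far enough apart. Tuza and Voigt \cite{TV} showed that distance four is not enough in general. Dvo\v{r}\'ak, Lidick\'y, Mohar, and Postle \cite{DLMP} proved that some large constant is enough. This was extended to surfaces by Postle and Thomas \cite{PT2}, and to precolored components by Nevin \cite{Ne}.

These theorems say nothing about precolored vertices which are close together, and the first case to consider is that of two vertices $u,v$. If $u$ and $v$ lie on a common face, then the precoloring extends by Theorem \ref{Thom}. Axenovich, Hutchinson, and Lastrina \cite{AHL} proved that it also extends if no cycle of length three or four separates $u$ from $v$. To our knowledge, the remaining case has been open. In that case the distance from $u$ to $v$ is small, and arbitrarily many short cycles may be nested between them. Our main result removes all of these hypotheses.

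\begin{theorem}\label{Main}
Let $G$ be a planar graph, let $u,v\in V(G)$, and let $L$ be a list-assignment for $G$ in which every vertex other than $u,v$ has a list of size at least five. Then every $L$-coloring of $\{u,v\}$ extends to an $L$-coloring of $G$.
\end{theorem}

The number two cannot be increased, even if the precolored vertices are pairwise nonadjacent. To see this, take a plane $K_4$ with vertices $a,b,c,d$. Place in the faces $abd$, $bcd$, $cad$ three new vertices, precolored $4,5,6$ respectively, and join each to the three vertices of its face. Let
\[L(a)=\{1,2,3,4,6\},\quad L(b)=\{1,2,3,4,5\},\quad L(c)=\{1,2,3,5,6\},\quad L(d)=\{1,2,4,5,6\}.\]
Only the colors $1,2,3$ remain for the $K_4$, so the precoloring does not extend. We do not determine the least distance which suffices for three or more precolored vertices.

Theorem \ref{Main} has the following consequences. The first case of 2) is due to Campos and Havet \cite{CH}.

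\begin{cor}\label{Cons} Let $G$ be a plane graph.
\begin{enumerate}[label=\arabic*)]
\itemsep-0.1em
\item If $U,U'$ are two faces of $G$, and each vertex which is incident to exactly $j$ of $U,U'$ has a list of size at least $5-j$, then $G$ is $L$-colorable; AND
\item Every graph obtained from $G$ by adding one edge, by identifying two nonadjacent vertices, or by adding one vertex of degree at most five, is 5-choosable.
\end{enumerate}
\end{cor}

The \emph{edge-width} $\ew(G)$ of a graph on a surface is the least length of a noncontractible cycle of $G$, or $\infty$ if there is no such cycle. We also prove the following version of Theorem \ref{Main} for surfaces. When all the sets $X_i$ in 2) are singletons, we recover the theorems on distant vertices in \cite{DLMP} and \cite{PT2}. The example above shows that these sets cannot have size three.

\begin{theorem}\label{Surf}
There is a constant $\gamma$ with the following property. Let $G$ be embedded on a surface of Euler genus $g$, let $X\subseteq V(G)$, and let $L$ be a list-assignment in which every vertex outside $X$ has a list of size at least five. Suppose that
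\begin{enumerate}[label=\arabic*)]
\itemsep-0.1em
\item $|X|\leq 2$ and $\ew(G)\geq\gamma\log_2(g+2)$; OR
\item $\ew(G)>\gamma g$, and $X$ is the union of sets $X_1,\ldots,X_m$, each of size at most two, which are pairwise of distance at least $\gamma$ apart.
\end{enumerate}
Then every $L$-coloring of $X$ extends to an $L$-coloring of $G$.
\end{theorem}

Our starting point is Nevin's treatment of the annulus between two precolored cycles \cite[Sections 3--5]{Ne}. He cuts the annulus open along a path and then extends the coloring until so few vertices have lists of size two that a theorem about discs applies. His argument needs a wide collar around the path and a graph with no short separating cycles. We follow the same plan, but we color only the path, and we deal with short separating cycles by choosing the path carefully.

Coloring a shortest path so that its neighbors keep three colors is an established technique, which appears in \cite{AHL}, \cite{CH}, and \cite{DLM}. In particular, Campos and Havet \cite{CH} use a specially chosen shortest path in a planar graph, and our Lemmas \ref{Switch}, \ref{Single}, and \ref{Double} should be regarded as variants of these earlier arguments. The new point is that the path can be chosen to satisfy two conditions at once (Proposition \ref{Path}). This lets us prescribe the colors of both of its ends while creating at most two lists of size two, which is exactly what Theorem \ref{TwoTwo} allows.

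\section{Conventions and Structure of this Paper}

Given an $L$-coloring $\phi$ of a set of vertices and an uncolored vertex $x$, we write $L_\phi(x)$ for the set of colors of $L(x)$ which $\phi$ does not use on a neighbor of $x$. For $S\subseteq V(G)$, we write $N(S)$ for the set of vertices outside $S$ with a neighbor in $S$. We need Theorem \ref{TwoTwo} for faces which are not necessarily bounded by cycles.

\begin{cor}\label{Face}
Let $H$ be a plane graph and $U$ be a face of $H$. Suppose that the vertices not incident to $U$ have lists of size at least five, and that those incident to $U$ have lists of size at least three, except for at most two vertices with lists of size two. Then $H$ is $L$-colorable.
\end{cor}

\begin{proof}
Regard $U$ as the outer face. If at most two vertices are incident to $U$, then $|V(H)|\leq 2$ and we are done. Otherwise, add edges in $U$ until its boundary is connected. Suppose the boundary walk repeats a vertex $x$, and let $axb$ be a subwalk. Some closed curve through $U$ and $x$ separates $a$ from $b$, so $a,b$ are distinct and nonadjacent. We can thus add the edge $ab$ alongside $axb$, which shortens the walk and keeps all of its vertices on the outer face. Repeating this, we obtain an outer cycle, and we apply Theorem \ref{TwoTwo}.
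\end{proof}

In Sections \ref{PathSec} and \ref{ColorSec}, we fix a planar graph $G$ and two vertices $u,v$ at finite distance $k\geq 2$. A \emph{geodesic} is a path $P=v_0v_1\cdots v_k$ with $v_0=u$ and $v_k=v$. Geodesics are induced paths, and $v_i$ has distance $i$ from $u$.

\begin{defn}
\emph{Let $P=v_0\cdots v_k$ be a geodesic. For $1\leq i\leq k-1$, we let $T_i(P)$ be the set of vertices adjacent to all three of $v_{i-1},v_i,v_{i+1}$, and we set $T_0(P):=\varnothing$. We write $t_i(P):=|T_i(P)|$, and we omit $P$ from the notation when it is clear.}
\end{defn}

\begin{obs}\label{Basic}
For every geodesic $P$, the following hold.
\begin{enumerate}[label=\arabic*)]
\itemsep-0.1em
\item Each vertex of $G\setminus P$ has at most three neighbors on $P$, and it has three if and only if it lies in some $T_i$; AND
\item If $x\in T_i$, then replacing $v_i$ by $x$ gives another geodesic, with the same sets $T_j$ for all $j$ with $|j-i|\geq 2$; AND
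\item $t_i\leq 2$ for each $i$.
\end{enumerate}
\end{obs}

Here, 1) holds because the indices of two neighbors of a vertex differ by at most two, 2) is immediate, and 3) holds because $G$ contains no $K_{3,3}$.

In Section \ref{PathSec} we choose a geodesic, by an argument which does not involve colors. In Section \ref{ColorSec} we color it. We prove Theorem \ref{Main} and Corollary \ref{Cons} in Section \ref{MainSec}, and Theorem \ref{Surf} in Section \ref{SurfSec}.

\section{Choosing a Geodesic}\label{PathSec}

An index $i$ with $t_i=2$ cannot always be avoided. However, we can clear either one of the two indices next to it.

\begin{lemma}\label{Switch}
Let $P=v_0\cdots v_k$ be a geodesic with $t_i(P)=2$. Then the following hold.
\begin{enumerate}[label=\arabic*)]
\itemsep-0.1em
\item If $i\geq 2$, there is a geodesic $P'$ which agrees with $P$ except possibly at $v_i$, with $t_{i-1}(P')=0$; AND
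\item If $i\leq k-2$, there is a geodesic $P'$ which agrees with $P$ except possibly at $v_i$, with $t_{i+1}(P')=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry between $u$ and $v$, it suffices to prove 1). Let $W:=T_i(P)\cup\{v_i\}$. Each of the three vertices of $W$ is adjacent to $v_{i-1}$ and $v_{i+1}$, and gives a geodesic when used in place of $v_i$. Suppose that 1) fails. Then, for each $w\in W$, some vertex $z_w$ is adjacent to all of $v_{i-2},v_{i-1},w$. Since $w$ has distance $i$ from $u$, the vertex $z_w$ has distance exactly $i-1$ from $u$, and $z_w\neq v_{i-1}$.

It follows that $Z:=\{v_{i-2}\}\cup\{z_w:w\in W\}$ is disjoint from $W\cup\{v_{i-1},v_{i+1}\}$. Furthermore, $G[Z]$ is connected and every vertex of $W$ has a neighbor in $Z$. Contracting $Z$ to a single vertex $z$, we obtain a $K_{3,3}$ with sides $W$ and $\{z,v_{i-1},v_{i+1}\}$, contradicting planarity.
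\end{proof}

We use 1) of Lemma \ref{Switch} along the whole path and 2) near its end.

\begin{prop}\label{Path}
There is a geodesic $P$ such that
\begin{enumerate}[label=\alph*)]
\itemsep-0.1em
\item For each $1\leq i\leq k-3$, if $t_i=2$ then $t_{i-1}=0$; AND
\item $t_{k-2}+t_{k-1}\leq 2$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $t_0=0$, condition a) always holds for $i=1$. If $k=2$, then every geodesic satisfies both conditions, so suppose $k\geq 3$. We order geodesics lexicographically by the sequence $(t_1,\ldots,t_{k-1})$. If $i\geq 2$, $t_i(P)=2$, and $t_{i-1}(P)>0$, then the geodesic $P'$ in 1) of Lemma \ref{Switch} is strictly smaller than $P$. This is because it has the same values $t_1,\ldots,t_{i-2}$ and a smaller value of $t_{i-1}$. Consider the following cases.

\textbf{Case 1:} Some geodesic has $t_{k-1}=0$.

Choose a smallest geodesic $P$ among those with $t_{k-1}=0$. Then b) holds by 3) of Observation \ref{Basic}. If a) fails for some $2\leq i\leq k-3$, then the smaller geodesic $P'$ above still has $t_{k-1}=0$, by 2) of Observation \ref{Basic}. This contradicts our choice of $P$.

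\textbf{Case 2:} Every geodesic has $t_{k-1}\geq 1$.

Choose a smallest geodesic $P$. Then $t_i=2$ implies $t_{i-1}=0$ for every $2\leq i\leq k-1$. This gives a), and it also gives b) if $t_{k-1}=2$. Now suppose that $t_{k-1}=1$. If $t_{k-2}=2$, then 2) of Lemma \ref{Switch} yields a geodesic with $t_{k-1}=0$, contradicting the assumption of Case 2. Thus $t_{k-2}\leq 1$, and b) holds.
\end{proof}

\section{Coloring the Geodesic}\label{ColorSec}

In this section, $P=v_0\cdots v_k$ is a geodesic and $L$ is a list-assignment in which every vertex other than $u,v$ has a list of size at least five.

\begin{defn}
\emph{Let $\phi$ be an $L$-coloring of an initial segment of $P$ which contains $v_{i+1}$. We say that $\phi$ \emph{protects} the index $i$ if $|L_\phi(x)|\geq 3$ for every $x\in T_i$.}
\end{defn}

By 1) of Observation \ref{Basic}, whether $\phi$ protects $i$ depends only on the colors of $v_{i-1},v_i,v_{i+1}$. In particular, the property is preserved when $\phi$ is extended along $P$. The next two lemmas show that one free vertex is enough to protect an index with $t_i\leq 1$, and that two free vertices are enough for an index with $t_i=2$.

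\begin{lemma}\label{Single}
Let $1\leq i\leq k-2$ and $t_i\leq 1$. Then every $L$-coloring $\phi$ of $v_0\cdots v_i$ extends to an $L$-coloring of $v_0\cdots v_{i+1}$ which protects $i$.
\end{lemma}

\begin{proof}
We have $|L_\phi(v_{i+1})|\geq 4$, so we may suppose that $T_i=\{x\}$ for some $x$. Since $x$ has two colored neighbors, there is a set $A\subseteq L_\phi(x)$ of size three. We give $v_{i+1}$ a color of $L_\phi(v_{i+1})\setminus A$.
\end{proof}

\begin{lemma}\label{Double}
Let $1\leq i\leq k-2$ and $t_i=2$. Then every $L$-coloring $\phi$ of $v_0\cdots v_{i-1}$ extends to an $L$-coloring of $v_0\cdots v_{i+1}$ which protects $i$.
\end{lemma}

\begin{proof}
Let $T_i=\{x,y\}$. Each of $x,y,v_i$ has exactly one colored neighbor, and $v_{i+1}$ has none. Choose sets $A\subseteq L_\phi(x)$ and $A'\subseteq L_\phi(y)$, each of size four. It suffices to find distinct colors $b\in L_\phi(v_i)$ and $c\in L(v_{i+1})$ such that $\{b,c\}$ is contained in neither $A$ nor $A'$.

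If some $c\in L(v_{i+1})$ lies outside $A\cup A'$, then we take any $b\in L_\phi(v_i)\setminus\{c\}$. Now suppose that $L(v_{i+1})\subseteq A\cup A'$. Since $|L(v_{i+1})|\geq 5$, this list meets both $A\setminus A'$ and $A'\setminus A$. In particular, $|A\cap A'|\leq 3$, so there is a $b\in L_\phi(v_i)\setminus(A\cap A')$. By symmetry, suppose that $b\notin A$, and take $c\in L(v_{i+1})\cap(A\setminus A')$. Then $b\neq c$, $b\notin A$, and $c\notin A'$, as required.
\end{proof}

\begin{prop}\label{Color}
Suppose that $P$ satisfies a) of Proposition \ref{Path}. Then, for each $0\leq j\leq k-2$, every $L$-coloring of $\{u\}$ extends to an $L$-coloring of $v_0\cdots v_j$ which protects all indices smaller than $j$.
\end{prop}

\begin{proof}
We use induction on $j$. For $j\leq 1$, any extension will do. Let $j\geq 2$, so that $1\leq j-1\leq k-3$. If $t_{j-1}\leq 1$, then we apply Lemma \ref{Single} to the coloring of $v_0\cdots v_{j-1}$ given by induction. If $t_{j-1}=2$, then we apply Lemma \ref{Double} to the coloring of $v_0\cdots v_{j-2}$ given by induction. The resulting coloring protects $j-1$ and all indices smaller than $j-2$. It also protects $j-2$, since $T_{j-2}=\varnothing$ by a).
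\end{proof}

\section{Completing the proof of Theorem \ref{Main}}\label{MainSec}

We now combine Propositions \ref{Path} and \ref{Color} to prove our main result, which we first restate.

\begin{thmA}
Let $G$ be a planar graph, let $u,v\in V(G)$, and let $L$ be a list-assignment for $G$ in which every vertex other than $u,v$ has a list of size at least five. Then every $L$-coloring of $\{u,v\}$ extends to an $L$-coloring of $G$.
\end{thmA}

\begin{proof}
Fix a plane embedding of $G$. If $u,v$ are equal, adjacent, or in different components, delete them. In each component of $G$, the remaining neighbors of the deleted vertices lie on a common face and keep at least three colors, so Corollary \ref{Face} applies. We may thus suppose that $u,v$ are at finite distance $k\geq 2$.

Let $P=v_0\cdots v_k$ be as in Proposition \ref{Path}. By Proposition \ref{Color}, the given color of $u$ extends to an $L$-coloring of $v_0\cdots v_{k-2}$ which protects all indices smaller than $k-2$. Give $v$ its prescribed color, and give $v_{k-1}$ any color of its list which differs from the colors of $v_{k-2}$ and $v$. Since $P$ is induced, we obtain an $L$-coloring $\phi$ of $P$.

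Let $H:=G\setminus P$. Since $P$ is connected, it lies in a single face $U$ of $H$, and every vertex of $H$ with a neighbor on $P$ is incident to $U$. The vertices not incident to $U$ thus have $L_\phi$-lists of size at least five. By 1) of Observation \ref{Basic}, every vertex $x$ of $H$ satisfies $|L_\phi(x)|\geq 2$. By the same observation and our choice of $\phi$, we have $|L_\phi(x)|\geq 3$ unless $x\in T_{k-2}\cup T_{k-1}$. By b) of Proposition \ref{Path}, there are at most two such vertices. Corollary \ref{Face} now gives an $L_\phi$-coloring of $H$, and its union with $\phi$ is the desired $L$-coloring of $G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cons}]
For 1), place a new vertex in each of $U,U'$ and join it to all the vertices incident to that face. Precolor the two new vertices with two new colors, add each new color to the lists of the neighbors of its vertex, and apply Theorem \ref{Main}.

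For 2), we may suppose that all lists have size exactly five. If an edge $uv$ is added, we precolor $u,v$ with distinct colors. If $u,v$ are identified, we precolor both with the same color from the list of the identified vertex. Finally, suppose that a vertex $w$ is added. If $w$ has degree at most four, we color it last. Otherwise, since $G$ contains no $K_5$, the vertex $w$ has two nonadjacent neighbors $u,v$. Either $L(u)\cap L(v)\neq\varnothing$, or $L(u)\cup L(v)\not\subseteq L(w)$. In both cases, we can precolor $u,v$ using at most one color of $L(w)$. After extending this to $G$ by Theorem \ref{Main}, a color remains for $w$.
\end{proof}

\section{Precolored Pairs on Surfaces}\label{SurfSec}

To prove Theorem \ref{Surf}, we need one black box. Let $H$ be a graph with list-assignment $L$, and let $Y\subsetneq V(H)$ be an independent set. We say that $H$ is \emph{$Y$-critical} if, for each proper subgraph $H'$ of $H$ which contains $Y$, some $L$-coloring of $Y$ extends to $H'$ but not to $H$. The following is the linear bound of Postle and Thomas \cite{PT2}. It is their Theorem 1.4, applied to the rooted critical graphs, which they prove to be strongly hyperbolic.

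\begin{theorem}\label{Linear}
There is an integer $\beta\geq 1$ such that the following holds. If $H$ embeds on a surface of Euler genus $g$ and is $Y$-critical for a list-assignment in which all vertices outside $Y$ have lists of size at least five, then $|V(H)|\leq\beta(g+|Y|)$.
\end{theorem}

We also use two standard facts (see \cite{MT}). First, an embedded graph with no noncontractible cycles is planar. Second, if $2r+1<\ew(H)$, then each ball of radius $r$ in $H$ induces a planar graph. The second fact follows from the first, since the fundamental cycles of a breadth-first search tree of the ball have length at most $2r+1$.

\begin{thmB}
There is a constant $\gamma$ with the following property. Let $G$ be embedded on a surface of Euler genus $g$, let $X\subseteq V(G)$, and let $L$ be a list-assignment in which every vertex outside $X$ has a list of size at least five. Suppose that
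\begin{enumerate}[label=\arabic*)]
\itemsep-0.1em
\item $|X|\leq 2$ and $\ew(G)\geq\gamma\log_2(g+2)$; OR
\item $\ew(G)>\gamma g$, and $X$ is the union of sets $X_1,\ldots,X_m$, each of size at most two, which are pairwise of distance at least $\gamma$ apart.
\end{enumerate}
Then every $L$-coloring of $X$ extends to an $L$-coloring of $G$.
\end{thmB}

\begin{proof}
Let $\gamma\geq 8\beta$ be an integer which is sufficiently large in terms of $\beta$, and suppose that some $L$-coloring of $X$ does not extend. Reduce the list of each vertex of $X$ to its prescribed color, and let $H$ be a minimal subgraph of $G$ which is not $L$-colorable. Then $H$ is connected and has at least one edge, and $X':=X\cap V(H)$ is independent in $H$. For each nonempty $S\subseteq V(H)\setminus X'$, let $H_S$ be the subgraph formed by the edges of $H$ with at least one end in $S$. Below, neighborhoods are taken in $H$.

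\begin{claim}\label{Crit} $H_S$ is $N(S)$-critical. \end{claim}

\begin{claimproof}
Every proper subgraph of $H_S$ which contains $N(S)$ is a subgraph of $H_S-e$ for some $e\in E(H_S)$. By minimality, there is an $L$-coloring $\psi$ of $H-e$, and the restriction of $\psi$ to $N(S)$ extends to $H_S-e$. If this restriction extended to $H_S$, then, using $\psi$ outside $S$, we would obtain an $L$-coloring of $H$, which is false.
\end{claimproof}

Taking $S=V(H)\setminus X'$, we have $H_S=H$ and $N(S)=X'$. Theorem \ref{Linear} thus gives
\begin{equation}\label{Size}
|V(H)|\leq\beta(g+|X'|),\qquad\textnormal{and}\qquad |V(H)|\leq\beta|X'|\ \textnormal{ if $H$ is planar.}
\end{equation}
To contradict Theorem \ref{Main}, it suffices to show that $H$ is planar and $|X'|\leq 2$.

\textbf{Case 1:} Condition 1) holds.

We only need to show that $H$ is planar. Suppose not. Then $\ew(G)$ is finite, and we let $r$ be the largest integer with $2r+1<\ew(G)$. Fix a vertex of $H$, and let $B_i$ be the ball of radius $i$ around it in $H$. Since $H[B_r]$ is planar, we have $B_r\neq V(H)$. Thus $|B_i|\geq i+1$ for each $i\leq r$.

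Let $8\beta\leq i<r$ and $S:=B_i\setminus X'$. The graph $H_S$ is contained in $H[B_{i+1}]$, so it is planar. Also, $N(S)\subseteq(B_{i+1}\setminus B_i)\cup X'$. By Claim \ref{Crit} and Theorem \ref{Linear},
\[|B_i|-2\leq|S|\leq\beta\left(|B_{i+1}|-|B_i|+2\right).\]
As $|B_i|\geq 8\beta\geq 4\beta+4$, it follows that $|B_{i+1}|\geq\left(1+\frac{1}{2\beta}\right)|B_i|$. Hence $|V(H)|\geq\left(1+\frac{1}{2\beta}\right)^{r-8\beta}$. Since $2r+3\geq\gamma\log_2(g+2)$ and $\gamma$ is large, this exceeds $\beta(g+2)$, contradicting (\ref{Size}).

\textbf{Case 2:} Condition 2) holds.

Let $s$ be the number of sets $X_i$ which meet $V(H)$, so that $|X'|\leq 2s$. Suppose that $s\geq 2$, and choose a vertex of $H$ in each of these sets. In $H$, the balls of radius $\lfloor(\gamma-1)/2\rfloor$ around the chosen vertices are pairwise disjoint. Since $H$ is connected, each ball has at least $\gamma/2\geq 4\beta$ vertices. We conclude that
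\begin{equation}\label{Lower}
|V(H)|\geq 4\beta s\qquad\textnormal{if } s\geq 2.
\end{equation}
By (\ref{Size}) and (\ref{Lower}), either $s\leq 1$ or $2s\leq g$. If $g\geq 1$, then in both cases (\ref{Size}) gives $|V(H)|\leq 3\beta g<\ew(G)$, so $H$ has no noncontractible cycle. Thus $H$ is planar, as it also is when $g=0$. Now (\ref{Size}) gives $|V(H)|\leq 2\beta s$, and so $s\leq 1$ by (\ref{Lower}). Hence $|X'|\leq 2$, which completes the proof of Theorem \ref{Surf}.
\end{proof}

\begin{thebibliography}{99}
\itemsep-0.1em
\bibitem{Al} M. O. Albertson, You can't paint yourself into a corner, \emph{J. Combin. Theory Ser. B} 73 (1998), 189--194.
\bibitem{AHL} M. Axenovich, J. P. Hutchinson, and M. A. Lastrina, List precoloring extension in planar graphs, \emph{Discrete Math.} 311 (2011), 1046--1056.
\bibitem{CH} V. Campos and F. Havet, 5-choosability of graphs with 2 crossings, preprint, 2011.
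\bibitem{DLM} Z. Dvo\v{r}\'ak, B. Lidick\'y, and B. Mohar, 5-choosability of graphs with crossings far apart, \emph{J. Combin. Theory Ser. B} 123 (2017), 54--96.
\bibitem{DLMP} Z. Dvo\v{r}\'ak, B. Lidick\'y, B. Mohar, and L. Postle, 5-list-coloring planar graphs with distant precolored vertices, \emph{J. Combin. Theory Ser. B} 122 (2017), 311--352.
\bibitem{MT} B. Mohar and C. Thomassen, \emph{Graphs on Surfaces}, Johns Hopkins University Press, 2001.
\bibitem{Ne} J. Nevin, Distant precolored components part III: The general case, arXiv preprint, 2022.
\bibitem{PT1} L. Postle and R. Thomas, Five-list-coloring graphs on surfaces I. Two lists of size two in planar graphs, \emph{J. Combin. Theory Ser. B} 111 (2015), 234--241.
\bibitem{PT2} L. Postle and R. Thomas, Hyperbolic families and coloring graphs on surfaces, \emph{Trans. Amer. Math. Soc. Ser. B} 5 (2018), 167--221; arXiv:1609.06749.
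\bibitem{Th} C. Thomassen, Every planar graph is 5-choosable, \emph{J. Combin. Theory Ser. B} 62 (1994), 180--181.
\bibitem{TV} Zs. Tuza and M. Voigt, A note on planar 5-list colouring: non-extendability at distance 4, \emph{Discrete Math.} 251 (2002), 169--172.
\end{thebibliography}

\end{document}
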